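\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\V}{\mathbb{V}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hq}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Val}{\mathrm{Val}}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Vi}{\mathcal{V}^{\infty}}
\newcommand{\Fil}{\mathcal{F}}
\newcommand{\herm}{\langle\cdot,\cdot\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newenvironment{proofof}[1]{\noindent{\it Proof of #1.}}{\hfill$\square$\medskip}

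\begin{document}

\title[Weyl's principle for unitary tensor valuations]{Weyl's principle for unitary equivariant tensor valuations and a Hadwiger theorem on K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The restriction of a unitary equivariant translation invariant tensor valuation to an arbitrary submanifold of complex or quaternionic space is shown to be intrinsic. This leads to a classification of the natural tensor valuations, first on Riemannian manifolds carrying closed $2$-forms, and then on K\"ahler manifolds. In addition, the algebra of unitary invariant valuations is realized on every almost K\"ahler manifold.
\end{abstract}
\maketitle

\section{Introduction}

Let $\V$ be a finite dimensional real vector space. A function $\mu$ on the convex bodies of $\V$ is a \emph{valuation} if
$$
\mu(K\cup L)+\mu(K\cap L)=\mu(K)+\mu(L)
$$
whenever $K\cup L$ is convex. We write $\Val(\V)$ for the space of real valued, continuous, translation invariant valuations, and $\Val_k(\V)$ for its $k$-homogeneous part.

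By Hadwiger's theorem \cite{Had}, the rotation invariant elements of $\Val(\R^n)$ are spanned by the intrinsic volumes. The $\U(m)$-invariant elements of $\Val(\C^m)$ were classified by Alesker \cite{Ale03}, and their algebra and integral geometry were worked out by Fu \cite{Fu} and Bernig and Fu \cite{BF}. For $\U(m)$-equivariant valuations with values in the symmetric tensors of rank $r$, the dimensions were found by Wannerer \cite{Wan} for $r=1$, and by B\"or\"oczky, Domokos and Solanes \cite{BDS} for all $r$. The scalar quaternionic dimensions are due to Bernig \cite{Ber}.

What carries the intrinsic volumes beyond convexity is Weyl's theorem \cite{Wey}: their values on a submanifold of $\R^n$ depend only on the induced metric. Alesker \cite{Ale07} observed that, by Nash's embedding theorem, they therefore span a canonical algebra of valuations on every Riemannian manifold. They are also the only valuations compatible with all isometric embeddings; see Fu and Wannerer \cite{FW} for this and for its extension to curvature measures.

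The hermitian counterpart meets an obstacle, since K\"ahler manifolds rarely admit holomorphic isometric embeddings into $\C^N$, even locally \cite{Cal}. Nevertheless, Bernig, Fu, Solanes and Wannerer \cite{BFSW} constructed a copy of $\Val(\C^m)^{\U(m)}$ on every K\"ahler manifold of complex dimension $m$, compatible with such embeddings. To our knowledge, it has not been known whether this compatibility characterizes their valuations, whether the complex structure has to be integrable, or whether tensor valuations obey any such principle. We settle these three questions.

\medskip
Let $\F$ be $\C$ or $\Hq$. We equip the right vector space $\F^N$ with the hermitian form $\langle x,y\rangle=\sum\bar x_iy_i$, whose group $\U(N,\F)$ is $\U(N)$ or $\Sp(N)$. If $\V$ is a hermitian space, then $\V^\vee$ denotes its space of $\F$-linear functionals. Evaluating tensors at $(\Re\xi)^r$ identifies $(\Val(\V)\otimes\Sb^r(\V))^{\U(\V)}$ with the space of equivariant maps
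$$
\Phi\colon\V^\vee\to\Val(\V)
$$
that are homogeneous real polynomials of degree $r$. We call these maps \emph{equivariant tensor valuations of rank $r$}. Each $\Phi(\xi)$ is a smooth valuation, so it can be restricted to submanifolds (see Section~\ref{sec:restriction}).

Our first result is Weyl's principle for these valuations. The submanifolds need not be complex.

\begin{theorem}\label{thm:weyl}
Let $\W$ be a finite dimensional real vector space, and let $\mu\in\Val(\W\oplus\F^N)$ be smooth and invariant under $\U(N,\F)$. For an embedding $(w,f)\colon M\to\W\oplus\F^N$, the restriction $(w,f)^*\mu$ depends only on $w$ and $f^*\herm$.

In particular, let $\Phi$ be an equivariant tensor valuation of any rank on $\F^N$, and fix $\xi\in(\F^N)^\vee$. For an embedding $f\colon M\to\F^N$, the restriction $f^*\Phi(\xi)$ depends only on $f^*\herm$ and $\xi\circ f$.
\end{theorem}

The form $f^*\herm$ is an example of an \emph{$\F$-structure}. By this we mean a sum $h=g+\omega$ of a Riemannian metric $g$ and a closed $2$-form $\omega$ with values in $\Im\F$. No relation between $g$ and $\omega$ is required. Almost K\"ahler manifolds carry $\C$-structures, and hyperk\"ahler manifolds carry $\Hq$-structures.

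A \emph{natural valuation of rank $r$} assigns a smooth valuation $\varphi(M,h,w)$ on $M$ to every manifold $M$ with an $\F$-structure $h$ and a smooth function $w\colon M\to\F$, in such a way that
\begin{enumerate}
\item[(N1)] $j^*\varphi(M,h,w)=\varphi(M',j^*h,w\circ j)$ for every embedding $j\colon M'\to M$;
\item[(N2)] adding a constant to $w$ does not change $\varphi(M,h,w)$;
\item[(N3)] $\varphi(M,h,\sum t_iw_i)$ is a homogeneous polynomial of degree $r$ in the real numbers $t_i$, for any finitely many functions $w_i$.
\end{enumerate}
For $r=0$ the function $w$ plays no role.

The flat analogue is a family $\Phi_\V$ of rank $r$ tensor valuations, one on each hermitian space, with $j^*\Phi_\V(\xi)=\Phi_{\V'}(\xi\circ j)$ for all $\F$-linear isometric embeddings $j\colon\V'\to\V$. We call such a family \emph{stable}. Let $\T^r(\F)$ be the space of stable families, and let $\T^r_k(\F)$ consist of the $k$-homogeneous ones. The sum $\bigoplus_r\T^r(\F)$ is an algebra under the Alesker product. Evaluating a natural valuation on hermitian spaces and linear functions produces a stable family.

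\begin{theorem}\label{thm:natural}
Every $\Phi\in\T^r(\F)$ extends to exactly one natural valuation $\varphi^\Phi$ of rank $r$, and all natural valuations of rank $r$ arise in this way. Moreover, $\varphi^{\Phi\cdot\Psi}=\varphi^\Phi\cdot\varphi^\Psi$.
\end{theorem}

A \emph{natural valuation on K\"ahler manifolds} is defined by the same three conditions, but only K\"ahler manifolds, holomorphic functions and holomorphic isometric embeddings are admitted. Although much less is now assumed, nothing new appears. No continuity with respect to the metric is needed.

\begin{theorem}\label{thm:kaehler}
The natural valuations of rank $r$ on K\"ahler manifolds are precisely the $\varphi^\Phi$ with $\Phi\in\T^r(\C)=\prod_{k\ge0}\T^r_k(\C)$, and $\Phi$ is uniquely determined. The dimensions are as follows:
$$
\begin{array}{cc||c}
 & & \dim\T^r_k(\C)\\ \hline\hline
r=0, & k\ge0 & 1+\lfloor \frac k2\rfloor\\
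r\ge1, & k=0 & 0\\
r=1, & k\ge1 & 2\lfloor \frac k2\rfloor\\
r=2, & k\ge1 & 3k+\lfloor \frac k2\rfloor\\
r\ge3, & k\ge1 & (3k-2)(r-1)+2
\end{array}
$$
For $m\ge k+2$, every $k$-homogeneous equivariant tensor valuation of rank $r$ on $\C^m$ can be written uniquely as $\sum_j|\xi|^{2j}\Phi^j_{\C^m}(\xi)$ with $\Phi^j\in\T_k^{r-2j}(\C)$.
\end{theorem}

The case $r=0$ characterizes the valuations of \cite{BFSW}. In general, the theorem says that the dimensions computed in \cite{BDS} count natural valuations on K\"ahler manifolds.

Recall from \cite{Fu} that $\T^0(\C)=\R[[s,t]]$, and that restriction maps this algebra onto $\Val(\C^m)^{\U(m)}=\R[s,t]/(f_{m+1},f_{m+2})$. Here $\deg s=2$, $\deg t=1$, and $f_j$ is the part of degree $j$ of $\log(1+s+t)$. Our last theorem removes integrability from the main result of \cite{BFSW}.

\begin{theorem}\label{thm:almost}
On an almost K\"ahler manifold of real dimension $2m$, the valuations $\varphi^\Phi$ with $\Phi\in\T^0(\C)$ form an algebra that is isomorphic to $\Val(\C^m)^{\U(m)}$ through $\varphi^\Phi\mapsto\Phi_{\C^m}$.
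\end{theorem}

\begin{corollary}\label{cor:spaceforms}
Let $\mu$ be a smooth valuation on complex projective or complex hyperbolic space that is invariant under holomorphic isometries. The restriction of $\mu$ to any smooth submanifold depends only on the restrictions of the metric and the K\"ahler form.
\end{corollary}

For example, the average Euler characteristic of the intersection of a compact submanifold of $\C P^m$ with a random complex projective subspace of given dimension is determined by these two tensors, since it is such a valuation \cite{BFS}.

The scalar case $\F=\C$, $\W=0$ of Theorem~\ref{thm:weyl} can also be deduced from the fact that unitary invariant valuations have constant coefficients \cite{BF}. That argument does not apply to tensor valuations in general, and we use a Fourier transform of differential forms instead. Such transforms were introduced into valuation theory, for another purpose, by Faifman and Wannerer \cite{FaW}. The calculus with two sets of anticommuting variables comes from supersymmetric proofs of the Chern--Gauss--Bonnet theorem \cite{MQ,BE}; see also \cite{KS}. Maps inducing a given metric and a given $2$-form were studied in \cite{DL}, but we need only an elementary local statement.

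\section{Restriction rules}\label{sec:restriction}

We begin with the facts that we need about the space $\Vi(M)$ of smooth valuations on a manifold $M$. Its elements are functions on the compact submanifolds with corners $K\subset M$. They are obtained by integrating a smooth density over $K$ and a smooth differential form over the normal cycle of $K$. See \cite{Ale06a,Ale06b,AF,Ale10} for proofs.

\begin{enumerate}
\item[(V1)] Smooth valuations form a sheaf of commutative algebras. For an embedding $j$, the restriction $j^*\mu(K)=\mu(j(K))$ is an algebra homomorphism.
\item[(V2)] The translation invariant elements of $\Vi(\V)$ form a dense graded subspace of $\Val(\V)$. They are represented by translation invariant forms.
\item[(V3)] There is a filtration $\Vi(M)=\Fil_0\supset\Fil_1\supset\cdots$ with $\Fil_k=0$ for $k>\dim M$. Each $\mu\in\Fil_k$ has at each point $p$ a \emph{symbol}
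$$
\sigma_p^k(\mu)\in\Val_k(T_pM),\qquad \sigma^k_p(\mu)(K)=\lim_{t\to0^+}t^{-k}\mu(\kappa(tK)),
$$
where $\kappa\colon T_pM\to M$ is any local diffeomorphism with $\kappa(0)=p$ and $d\kappa_0=\mathrm{id}$. We have $\mu\in\Fil_{k+1}$ if and only if all these symbols vanish. Restriction to a submanifold $M'$ preserves $\Fil_k$, and it restricts $\sigma^k_p(\mu)$ to $T_pM'$. A smooth element of $\Val_k(\V)$ lies in $\Fil_k$ and is its own symbol.
\end{enumerate}

Equivariant tensor valuations are smooth, by the following standard argument. By (V2) and averaging, the smooth ones of a given rank are dense among all of that rank. They are represented by equivariant translation invariant forms. These forms make up a finite dimensional space, because $\U(N,\F)$ is transitive on the sphere. So the dense subspace is the whole space.

\bigskip
The proof of Theorem~\ref{thm:weyl} goes as follows. We represent $\mu$ by a form on the cotangent bundle. Restricting $\mu$ amounts to integrating this form along fibres, and a Fourier transform turns the integration into a substitution. By invariant theory, only hermitian products of the three substituted vectors occur in the result. Finally, each of these products is a derivative of the induced hermitian form.

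Let $\V$ be an oriented euclidean space of dimension $n$, with inner product $u\cdot x$. For a compact submanifold with corners $K\subset\V$, let $\CC(K)\subset\V\times\V$ be the set of pairs $(x,u)$ such that $x\in K$ and $u$ is an outer normal at $x$, of any length including zero. It is an $n$-dimensional cycle. Its part over a stratum of $K$ is oriented by the splitting of $\V$ into the tangent and normal spaces of that stratum.

Call an $n$-form $\Omega=\Omega(u;dx,du)$ on $\V\times\V$ \emph{admissible} if its coefficients are smooth functions of $u$ alone and are $O(e^{-c|u|^2})$ for some $c>0$. Every smooth $\mu\in\Val(\V)$ can be written as
\begin{equation}\label{eq:rep}
\mu(K)=\int_{\CC(K)}\Omega
\end{equation}
with $\Omega$ admissible. Indeed, a form $\eta$ on the sphere bundle is replaced by $\rho(|u|)\,d|u|\wedge\eta$, where $\rho$ is a suitably normalized bump function on $(0,\infty)$. The volume form is multiplied by a bump function of $u$ that equals $1$ at the origin. If $\mu$ is invariant under a compact group of rotations, then averaging makes $\Omega$ invariant too.

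Let $z$ be a vector of $n$ commuting variables, and let $a,b$ be vectors of $n$ anticommuting variables, which also anticommute with $du$. Put
\begin{equation}\label{eq:hat}
\widehat\Omega(z,a,b)=\int_{\V}\exp\big(\sqrt{-1}\,(u\cdot z+du\cdot b)\big)\wedge\Omega(u;a,du).
\end{equation}
Here the integral is applied to the terms of top degree in $du$. This is an entire function of $z$ with values in the complexified exterior algebra generated by $a$ and $b$. A rotation that preserves $\Omega$ also preserves $\widehat\Omega$, acting on $z,a,b$ simultaneously.

Now let $U\subset\R^d$ be open, and let $e\colon U\to\V$ be an embedding. We write $e_i$ and $e_{ij}$ for its partial derivatives. Take commuting variables $y^1,\dots,y^d$ and anticommuting variables $\alpha^1,\dots,\alpha^d,\beta^1,\dots,\beta^d$, and set
\begin{equation}\label{eq:ABZ}
A=\sum_i e_i\,\alpha^i,\qquad B=\sum_j e_j\,\beta^j,\qquad Z=\sum_j e_j\,y^j+\sum_{i,j}e_{ij}\,\alpha^i\beta^j .
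\end{equation}
The second sum in $Z$ is nilpotent, so $Z$ can be substituted for $z$ by Taylor's formula.

\begin{lemma}\label{lem:substitution}
Let $\mu$ be given by \eqref{eq:rep}, and let $e^0,\dots,e^s\colon U\to\V$ be embeddings with associated vectors $A_l,B_l,Z_l$. If $\sum_l c_l\,\widehat\Omega(Z_l,A_l,B_l)=0$ for some real constants $c_l$, then $\sum_l c_l\,(e^l)^*\mu=0$.
\end{lemma}

\begin{proof}
For one embedding $e$, consider the maps
\begin{align*}
J&\colon U\times\V\to\V\times\V, & J(x,u)&=(e(x),u),\\
T&\colon U\times\V\to U\times\R^d, & T(x,u)&=(x,p),\quad p_j=u\cdot e_j(x).
\end{align*}
The map $T$ is a submersion whose fibres are translates of the normal spaces of $e$. We orient them so that the tangent space followed by the normal space gives the orientation of $\V$.

A vector $u$ is an outer normal of $e(K)$ at $e(x)$ exactly when $p$ is an outer normal of $K$ at $x$. Thus $\CC(e(K))=J(T^{-1}\CC(K))$, and the orientations agree on every stratum. By Fubini's theorem,
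$$
e^*\mu(K)=\int_{\CC(K)}\Omega_e,\qquad \Omega_e:=T_*J^*\Omega,
$$
where $T_*$ denotes integration along the fibres.

Identify $\alpha^i$ with $dx^i$, and let $E=\exp\big(\sqrt{-1}\sum_j(p_jy^j+dp_j\,\beta^j)\big)$. Consider the integral $\int_{\R^d}E\wedge\Omega_e$ over the variable $p$. Up to nonzero constant factors, its coefficients are the Fourier transforms in $p$ of all the coefficients of $\Omega_e$. It therefore depends linearly and injectively on $\Omega_e$.

Since $T^*dp_j=du\cdot e_j+\sum_i(u\cdot e_{ij})\alpha^i$, we have
$$
T^*E=\exp\big(\sqrt{-1}\,(u\cdot Z+du\cdot B)\big),\qquad J^*\Omega=\Omega(u;A,du).
$$
The projection formula gives
$$
\int_{\R^d}E\wedge\Omega_e=\int_\V T^*E\wedge J^*\Omega=\widehat\Omega(Z,A,B).
$$
So the hypothesis implies $\sum_l c_l\,\Omega_{e^l}=0$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:gauss}
Let $q$ be a real bilinear form on $\V$. Each of the nine products $q(X,Y)$ with $X,Y\in\{A,B,Z\}$ is obtained from the tensor $e^*q$ by a linear differential operator that does not depend on $e$.
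\end{lemma}

\begin{proof}
This is clear for $X,Y\in\{A,B\}$. For instance, $q(A,B)=\sum(e^*q)_{ij}\,\alpha^i\beta^j$. Introduce the odd derivations
$$
D=\sum_i\Big(\alpha^i\frac{\partial}{\partial x^i}+y^i\frac{\partial}{\partial\beta^i}\Big),\qquad
D'=\sum_i\Big(\beta^i\frac{\partial}{\partial x^i}-y^i\frac{\partial}{\partial\alpha^i}\Big).
$$
The symmetry of the second and third derivatives of $e$ gives
$$
DA=0,\quad DB=Z,\quad DZ=0,\qquad D'A=-Z,\quad D'B=0,\quad D'Z=0.
$$
Consequently,
\begin{gather*}
q(A,Z)=-D\,q(A,B),\qquad q(Z,B)=-D'q(A,B),\\
q(Z,Z)=D'D\,q(A,B).
\end{gather*}
The products $q(Z,A)$ and $q(B,Z)$ are obtained by applying this to the transpose of $q$.
\end{proof}

\begin{example}
Let $q$ be the inner product. At the centre of normal coordinates,
$$
q(Z,Z)=|y|^2+\sum(e_{ij}\cdot e_{kl})\,\alpha^i\beta^j\alpha^k\beta^l,
$$
and the lemma reduces to the Gauss equation.

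Now let $q=\Im\herm$ on $\C^N$. The numbers $q(e_{ij},e_k)$ are not intrinsic: for a plane curve parametrized by arc length they give the curvature. The point of the lemma is that they enter only through alternating combinations, such as $q(e_{ij},e_k)-q(e_{kj},e_i)=\partial_j(e^*q)_{ik}$.
\end{example}

\begin{proposition}\label{prop:polynomial}
Let $\mu$ be as in Theorem~\ref{thm:weyl}, and fix a map $w\colon U\to\W$.
\begin{itemize}
\item[(i)] If $(w,f)$ and $(w,f')$ are embeddings with $f^*\herm=f'^*\herm$, then $(w,f)^*\mu=(w,f')^*\mu$.
\item[(ii)] Let $\lambda_0,\dots,\lambda_{2d+1}$ be distinct real numbers, and let $(w,f_l)$ be embeddings with $f_l^*\herm=h_0+\lambda_l\omega$. Here $h_0$ is a fixed tensor and $\omega$ is a fixed $2$-form with values in $\Im\F$. Then the restrictions $(w,f_l)^*\mu$ are the values at the $\lambda_l$ of a polynomial of degree at most $2d$ with coefficients in $\Vi(U)$.
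\end{itemize}
\end{proposition}

\begin{proof}
Let $\V=\W\oplus\F^N$, and choose an invariant admissible form $\Omega$ representing $\mu$. Expand $\widehat\Omega=\sum_\nu\widehat\Omega_\nu$ by degree in $z$. The series converges locally uniformly together with all derivatives, and each $\widehat\Omega_\nu$ is an invariant polynomial in $z,a,b$.

Let $\mathcal Q$ be the set of real components of $\herm$, viewed as bilinear forms on $\V$. It consists of one symmetric form and either one or three skew forms. By the first fundamental theorem of invariant theory for $\GL(N,\C)$ and $\Sp(2N,\C)$ (see \cite[Chapter 5]{GW}), the $\U(N,\F)$-invariant multilinear forms on $\F^N$ are linear combinations of products of elements of $\mathcal Q$. After symmetrizing in $z$ and alternating in $a$ and in $b$, we see that $\widehat\Omega_\nu$ is a polynomial in
\begin{itemize}
\item the $\W$-coordinates of $z,a,b$, and
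\item the products $q(X,Y)$ with $q\in\mathcal Q$ and $X,Y\in\{z,a,b\}$.
\end{itemize}
We may omit $q(z,z)$ for skew $q$, since it is zero.

Now substitute $(Z,A,B)$ for $(z,a,b)$. The quantities of the first kind are determined by $w$. Those of the second kind are determined by $f^*\herm$, by Lemma~\ref{lem:gauss}. Hence (i) follows from Lemma~\ref{lem:substitution}.

In the situation of (ii), only the products with skew $q$ depend on $\lambda_l$, and they are affine functions of it. Each of them contains $A$ or $B$, so all its terms have positive degree in $\alpha,\beta$. A product of more than $2d$ such terms vanishes. Thus $\widehat\Omega_\nu(Z_l,A_l,B_l)$ is the value at $\lambda_l$ of a polynomial of degree at most $2d$.

Let $c_l=\prod_{i\ne l}(\lambda_l-\lambda_i)^{-1}$. A sequence $(v_l)$ in a real vector space is the sequence of values of such a polynomial if and only if $\sum_l c_lv_l=0$. Summing over $\nu$ and applying Lemma~\ref{lem:substitution} proves (ii).
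\end{proof}

\begin{proofof}{Theorem~\ref{thm:weyl}}
By (V1) the first assertion is local, so it follows from Proposition~\ref{prop:polynomial}~(i).

For the second, let $\xi\neq0$. After a unitary change of coordinates we have $\xi=|\xi|\,x_1$, and $\Phi(\xi)$ is invariant under $\U(N-1,\F)$. Take $\W=\F$ to be the first coordinate axis. The first coordinate of $f$ is determined by $\xi\circ f$. The hermitian form induced by the remaining coordinates is then determined by $f^*\herm$, so the first assertion applies. If $\xi=0$, take $\W=0$.
\end{proofof}

\begin{remark}\mbox{}
\begin{itemize}
\item[(i)] The proof shows that the form $\Omega_e$ itself is intrinsic. So the theorem also holds for invariant smooth curvature measures, which are obtained by integrating only over the part of $\CC(K)$ above a Borel set.
\item[(ii)] Tensors of other symmetry types are covered as well. One evaluates them on several functionals and takes for $\W$ the orthogonal complement of the common kernel.
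\end{itemize}
\end{remark}

\section{The space of natural valuations}\label{sec:natural}

Let $h$ be an $\F$-structure on a manifold $U$, and let $w\colon U\to\F$ be smooth. A \emph{model} for $(h,w)$ is a pair $(f,\xi)$, consisting of an embedding $f\colon U\to\F^N$ and a functional $\xi\in(\F^N)^\vee$, such that
$$
f^*\herm=h,\qquad d(\xi\circ f)=dw.
$$
Models need not exist. For example, a model of a K\"ahler structure has to be holomorphic. They do exist locally once the $2$-form has been scaled down.

\begin{lemma}\label{lem:models}
Let $g+\omega$ be an $\F$-structure on $M$, and let $w_1,\dots,w_s\colon M\to\F$ be smooth. Every point has a neighbourhood $U$ and a number $\delta>0$ with the following property. For $|\lambda|<\delta$ there are an embedding $f_\lambda\colon U\to\F^N$ and functionals $\xi_1,\dots,\xi_s$ such that
$$
f_\lambda^*\herm=g+\lambda\omega,\qquad \xi_i\circ f_\lambda=w_i\quad(1\le i\le s).
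$$
\end{lemma}

\begin{proof}
Let $U$ be a coordinate ball that is relatively compact in a larger one. Let $\iota$ run through the one or three standard imaginary units of $\F$. The $2$-forms $\omega$ and $\sum_i\Im w_i^*\herm$ are closed. By the Poincar\'e lemma, there are real functions $a_{\iota l},b_{\iota l}$ on the larger ball with
$$
\omega=\sum_{\iota,l}\iota\,dx^l\wedge da_{\iota l},\qquad
\sum_i\Im w_i^*\herm=\sum_{\iota,l}\iota\,dx^l\wedge db_{\iota l}.
$$
For $\varepsilon>0$, let $F_\lambda$ be the map whose $\F$-valued components are
$$
\varepsilon w_i\qquad\text{and}\qquad \varepsilon x^l+\iota\,\varepsilon^{-1}(\lambda a_{\iota l}-\varepsilon^2b_{\iota l}).
$$
For real functions $v,v'$, the function $v+\iota v'$ induces a form with imaginary part $\iota\,dv\wedge dv'$. Therefore $\Im F_\lambda^*\herm=\lambda\omega$.

If $|\lambda|<\delta:=\varepsilon^2$, then $dF_\lambda=O(\varepsilon)$ uniformly on $U$. So for small $\varepsilon$, the tensor $g-\Re F_\lambda^*\herm$ is a Riemannian metric on $U$. By Nash's theorem \cite{Nash}, it is induced by a smooth embedding $G_\lambda\colon U\to\R^{N'}\subset\F^{N'}$. Take $f_\lambda=(F_\lambda,G_\lambda)$ and $\xi_i=\varepsilon^{-1}x_i$.
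\end{proof}

\begin{proposition}\label{prop:extension}
Let $\Phi\in\T^r(\F)$, let $g+\omega$ be an $\F$-structure on a $d$-dimensional manifold $M$, and let $w\colon M\to\F$ be smooth. There is a unique polynomial $P^\Phi(\lambda)$ with coefficients in $\Vi(M)$ such that
\begin{equation}\label{eq:P}
P^\Phi(\lambda)|_U=f^*\Phi_{\F^N}(\xi)
\end{equation}
whenever $\lambda\in\R$ and $(f,\xi)$ is a model for $(g+\lambda\omega,w)$ on an open set $U$. Its degree is at most $2d$.
\end{proposition}

\begin{proof}
Consider finitely many models $(f_l,\xi_l)$ for $(g+\lambda_l\omega,w)$ on a coordinate ball. Regard them all as maps into one space $\F^N$ whose last coordinate is not used. Using this coordinate, extend each $\xi_l$ to a functional of norm $R$, where $R$ is large and independent of $l$. Since $\Phi$ is stable, this does not change the valuations $f_l^*\Phi(\xi_l)$.

After applying unitary maps and translations, we may assume that $\xi_l=Rx_1$ and $f_l=(w/R,f_l')$ for all $l$. Then
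$$
f_l'^*\herm=g-R^{-2}w^*\herm+\lambda_l\omega .
$$
Apply Proposition~\ref{prop:polynomial} to the $\U(N-1,\F)$-invariant valuation $\Phi_{\F^N}(Rx_1)$. Part (i) shows that the right side of \eqref{eq:P} does not depend on the model. Part (ii) shows that its values at any $2d+2$ parameters that admit models lie on a polynomial of degree at most $2d$.

By Lemma~\ref{lem:models}, near each point all sufficiently small $\lambda$ admit models. Interpolating at $2d+1$ of them defines a polynomial near that point. By the previous paragraph, it satisfies \eqref{eq:P} for every real $\lambda$ and every model, and it is the only such polynomial. These local polynomials agree on overlaps, so their coefficients glue by (V1).
\end{proof}

\begin{proofof}{Theorem~\ref{thm:natural}}
Define
$$
\varphi^\Phi(M,g+\omega,w)=P^\Phi(1).
$$
The restriction of a model to a submanifold is a model. So (N1) holds for $P^\Phi(\lambda)$ locally when $\lambda$ is small. Both sides are polynomials in $\lambda$, so it holds for $\lambda=1$. In the same way, (V1) gives $P^{\Phi\cdot\Psi}=P^\Phi\cdot P^\Psi$. Property (N2) is immediate.

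For (N3), use Lemma~\ref{lem:models} with all the functions $w_i$. For small $\lambda$, the polynomial associated with $\sum t_iw_i$ takes the value $f_\lambda^*\Phi(\sum t_i\xi_i)$, which is homogeneous of degree $r$ in the $t_i$. The value at $\lambda=1$ is a fixed linear combination of $2d+1$ such values.

A hermitian space with a linear function is its own model, so $\varphi^\Phi$ extends $\Phi$.

Conversely, let $\varphi$ be a natural valuation. By (N1) and (N2), the valuation $\varphi(\V,\herm,\xi)$ is translation invariant. By (N1) and (N3), these valuations form a stable family $\Phi$. Replacing $\varphi$ by $\varphi-\varphi^\Phi$, we may assume that $\Phi=0$, and we must show that $\varphi=0$. By (N1) and (N2), $\varphi$ vanishes wherever there is a model.

Fix $(M,g+\omega,w)$, take $U$ and $\delta$ from Lemma~\ref{lem:models}, and choose $L>\max\{1,1/\delta\}$. Multiplying the imaginary part of every $\F$-structure by $L$ before applying $\varphi$ gives another natural valuation. Let $\Psi$ be its stable family. For $|\lambda|<\delta$ we have
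$$
\varphi(U,g+L\lambda\omega,w)=f_\lambda^*\Psi(\xi)=P^\Psi(\lambda)|_U .
$$
The left side vanishes for $|\lambda|<\delta/L$, because $(g+L\lambda\omega,w)$ then has a model. Hence $P^\Psi|_U=0$. Taking $\lambda=1/L$ gives $\varphi(U,g+\omega,w)=0$, and $\varphi=0$ follows from (V1).
\end{proofof}

Restriction to subspaces preserves the degree of homogeneity. Therefore the homogeneous components of a stable family are stable, and $\T^r(\F)=\prod_k\T^r_k(\F)$. If $\Phi\in\T^r_k(\F)$, then all coefficients of $P^\Phi$ lie in $\Fil_k$ by (V3). In particular, only the components with $k\le\dim M$ contribute on $M$.

\section{K\"ahler and almost K\"ahler manifolds}\label{sec:kaehler}

In this section $\F=\C$. The uniqueness proof of Section~\ref{sec:natural} is not available for K\"ahler manifolds, since scaling the $2$-form leads out of this class. Instead, we make a given K\"ahler manifold tangent to a flat one inside a third.

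\begin{lemma}\label{lem:tangent}
Let $w$ be a holomorphic function on a K\"ahler manifold $M$ of complex dimension $m$, and let $p\in M$. There are a K\"ahler manifold $\widetilde M$, a holomorphic function $\widetilde w$ on it, and complex submanifolds $M_0,M_1$ through a point $o$ such that:
\begin{itemize}
\item[(i)] $(M_0,\widetilde w)$ is isomorphic to an open subset of $\C^m$ with an affine function;
\item[(ii)] $(M_1,\widetilde w)$ is isomorphic to a neighbourhood of $p$ in $(M,w)$, with $o$ corresponding to $p$;
\item[(iii)] $T_oM_0=T_oM_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose holomorphic coordinates $z$ centred at $p$ and a local K\"ahler potential of the form $|z|^2+\psi(z)$ with $\psi=O(|z|^3)$. This is achieved by a linear change of coordinates and by subtracting a pluriharmonic polynomial.

By Taylor's formula, $\psi$ is a sum of cubic monomials in $z,\bar z$ multiplied by smooth functions. Each cubic monomial is divisible by some $z_iz_j$ or by its conjugate. Since $\psi$ is real, we can write
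$$
\psi=\Re\sum_{i\le j}z_iz_j\,a_{ij}(z),\qquad w=w(p)+\xi(z)+\sum_{i\le j}z_iz_j\,c_{ij}(z).
$$
Here the $a_{ij}$ are smooth with $a_{ij}(0)=0$, the $c_{ij}$ are holomorphic, and $\xi$ is linear.

Introduce further complex coordinates $v_{ij}$ for $i\le j$, and put
\begin{align*}
\widetilde\psi&=|z|^2+\Re\sum v_{ij}\,a_{ij}(z)+C\Re\sum\bar v_{ij}(v_{ij}-z_iz_j),\\
\widetilde w&=w(p)+\xi(z)+\sum v_{ij}\,c_{ij}(z).
\end{align*}
The quadratic part of $\widetilde\psi$ at the origin $o$ is $|z|^2+C|v|^2$ plus a term that is bilinear in $z$ and $v$ and independent of $C$. For large $C$, the function $\widetilde\psi$ is therefore a K\"ahler potential on a neighbourhood $\widetilde M$ of $o$.

Let $M_0=\{v=0\}$ and $M_1=\{v_{ij}=z_iz_j\text{ for all }i\le j\}$. On $M_0$, the pair $(\widetilde\psi,\widetilde w)$ restricts to $(|z|^2,w(p)+\xi)$. On $M_1$ it restricts to $(|z|^2+\psi,w)$. Both submanifolds have tangent space $\{v=0\}$ at $o$.
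\end{proof}

Next we relate stable families to the spaces studied in \cite{BDS}. Fix $k$, and let $E^r(m)$ be the space of $k$-homogeneous equivariant tensor valuations of rank $r$ on $\C^m$. By \cite[Theorem 1.1]{BDS}, its dimension $e_r$ does not depend on $m$ when $m\ge k+2$. If $k=0$, then $e_r$ is $1$ for even $r$ and $0$ for odd $r$. If $k\ge1$, then $e_0=1+\lfloor k/2\rfloor$ and
\begin{equation}\label{eq:BDS}
\begin{aligned}
e_{2l}&=(3k-2)l^2+2l+2\lfloor k/2\rfloor+1 &&(l\ge1),\\
e_{2l+1}&=(3k-2)l^2+3kl+2\lfloor k/2\rfloor &&(l\ge0).
\end{aligned}
\end{equation}

\begin{proposition}\label{prop:stable}
For $m\ge k+2$, the map
$$
\bigoplus_{0\le j\le r/2}\T_k^{r-2j}(\C)\to E^r(m),\qquad (\Phi^j)\mapsto\sum_j|\xi|^{2j}\Phi^j_{\C^m}(\xi),
$$
is bijective.
\end{proposition}

\begin{proof}
Consider the map $E^r(m+1)\to E^r(m)$ that extends $\xi$ by zero and then restricts the valuation to $\C^m$. We claim that it is injective.

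Let $\Phi$ lie in its kernel. By equivariance, $\Phi(\xi)$ vanishes on every complex subspace of dimension $m$ that contains the vector dual to $\xi$. As $m\ge k+2$, it vanishes on all real subspaces of dimension $k+1$. By the theorem of Klain and Schneider \cite{Kla95,Sch}, a nonzero homogeneous element of $\Val(\R^n)$ that vanishes on all hyperplanes has degree $n-1$ or $n$. Induction on the dimension of the subspace now gives $\Phi(\xi)=0$, proving the claim.

Since the two dimensions agree, the map is bijective. So each element of $E^r(m)$ belongs to a unique compatible sequence $(\Phi_N)_{N\ge k+2}$.

Let $\V$ be a hermitian space, $\xi\in\V^\vee$ and $\tau\ge|\xi|^2$. Embed $\V$ isometrically as a proper subspace of some $\C^N$ with $N\ge k+2$. Extend $\xi$ to a functional $\widetilde\xi$ with $|\widetilde\xi|^2=\tau$, and let $\Phi(\V,\xi,\tau)$ be the restriction of $\Phi_N(\widetilde\xi)$ to $\V$. By equivariance and compatibility, this does not depend on the choices made. It follows that for a subspace $\V'\subset\V$,
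\begin{equation}\label{eq:tau}
\Phi(\V,\xi,\tau)|_{\V'}=\Phi(\V',\xi|_{\V'},\tau).
\end{equation}

We may take $\widetilde\xi=\xi+cx_N$, where $c$ is real and $x_N$ vanishes on $\V$. The result is a homogeneous polynomial of degree $r$ in $(\xi,c)$, and it is even in $c$. Since $c^2=\tau-|\xi|^2$, we obtain
$$
\Phi(\V,\xi,\tau)=\sum_j\tau^j\,\Phi^j_\V(\xi),
$$
with $\Phi^j_\V$ homogeneous of degree $r-2j$. Comparing coefficients of $\tau$ in \eqref{eq:tau} shows that the families $\Phi^j$ are stable. Taking $\tau=|\xi|^2$ proves surjectivity.

Conversely, for stable families $\Phi^j$ the sums $\sum_j|\xi|^{2j}\Phi^j_{\C^N}(\xi)$ form a compatible sequence, and the construction above recovers the $\Phi^j$ from it. This proves injectivity.
\end{proof}

\begin{proofof}{Theorem~\ref{thm:kaehler}}
Each $\varphi^\Phi$ is natural on K\"ahler manifolds, and its values on the spaces $\C^m$ determine $\Phi$.

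Let $\varphi$ be any natural valuation of rank $r$ on K\"ahler manifolds. As in Section~\ref{sec:natural}, its values on hermitian spaces with linear functions form a stable family $\Phi$. After subtracting $\varphi^\Phi$, we may assume that these values vanish.

We show by induction on $k$ that $\varphi(M,h,w)\in\Fil_k$ for all K\"ahler manifolds and all holomorphic functions simultaneously. The case $k=0$ is trivial. Assume the statement for $k$, fix $(M,h,w)$ and $p\in M$, and apply Lemma~\ref{lem:tangent}.

The valuation $\widetilde\varphi$ that $\varphi$ assigns to $(\widetilde M,\widetilde w)$ lies in $\Fil_k$, and its restriction to $M_0$ is zero. By (V3), the symbol $\sigma^k_o(\widetilde\varphi)$ vanishes on $T_oM_0=T_oM_1$. Its restriction to $T_oM_1$ is the symbol $\sigma^k_p(\varphi(M,h,w))$. As $p$ was arbitrary, $\varphi(M,h,w)\in\Fil_{k+1}$. This completes the induction, and $\varphi=0$ by (V3).

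The last assertion of the theorem is Proposition~\ref{prop:stable}. It gives $\dim\T^r_k(\C)=e_r-e_{r-2}$, where $e_{-1}=e_{-2}=0$. The table now follows from \eqref{eq:BDS} and the values listed just before it.
\end{proofof}

For Theorem~\ref{thm:almost} we need an explicit form $\Omega$ in the scalar case. The \emph{Klain function} of an even $\mu\in\Val_k(\V)$ assigns to a $k$-dimensional subspace $E$ the ratio of $\mu|_E$ to the volume on $E$. It determines $\mu$ \cite{Kla00}. The next lemma restates the fact, due to Bernig and Fu \cite{BF}, that unitary invariant valuations have constant coefficients.

\begin{lemma}\label{lem:constant}
Every $\mu\in\Val_k(\C^N)^{\U(N)}$ is represented by an admissible form with
$$
\widehat\Omega(z,a,b)=e^{-z\cdot z/2}\,Q(a,b).
$$
Here $Q$ is invariant, has degree $k$ in each of $a$ and $b$, and restricts to zero on every subspace on which $\mu$ vanishes.
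\end{lemma}

\begin{proof}
Put $\V=\C^N$ and $\omega_0=\Im\herm$. By \cite{BF}, the Klain function of $\mu$ is a linear combination of the elementary symmetric functions of the squared cosines of the K\"ahler angles. The $j$-th of these is proportional to the squared norm of $\omega_0^j|_E$. Hence the Klain function has the form $Q_0(\eta,\eta)$, where $\eta$ is a unit $k$-vector spanning $E$ and $Q_0\in\Lambda^k\V^*\otimes\Lambda^k\V^*$.

Evaluation on the pairs $(\eta,\eta)$ with $\eta$ decomposable is injective on the Schur summand of type $(2^k)$ of this tensor product, and it is zero on the other summands. We choose $Q_0$ in the summand of type $(2^k)$. It is then unique, and hence invariant. Restriction to subspaces preserves this summand. So $Q_0$ vanishes on each subspace on which the Klain function does.

Applying the Hodge star to the second factor of $Q_0$ gives a constant form $\Omega_0$ of degree $k$ in $dx$ and degree $2N-k$ in $du$. The form $e^{-|u|^2/2}\Omega_0$ defines an even $k$-homogeneous valuation. For $K\subset E$, only the part $K\times E^\perp$ of $\CC(K)$ contributes to it. Its Klain function is therefore a nonzero constant multiple of $Q_0(\eta,\eta)$. So a multiple $\Omega$ of this form represents $\mu$.

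In \eqref{eq:hat}, integration over $u$ transforms the Gaussian into a Gaussian, and extracting the top degree in $du$ undoes the Hodge star up to a constant. Thus $Q$ is a constant multiple of $Q_0$.
\end{proof}

\begin{proofof}{Theorem~\ref{thm:almost}}
Let $g+\omega$ be the $\C$-structure of the almost K\"ahler manifold $M$, and put $d=2m$. Each $(T_xM,g_x+\omega_x)$ is a hermitian space isomorphic to $\C^m$. Both $\Phi\mapsto\varphi^\Phi$ and $\Phi\mapsto\Phi_{\C^m}$ are algebra homomorphisms on $\T^0(\C)$, and the second is onto $\Val(\C^m)^{\U(m)}$. It suffices to show that they have the same kernel.

Suppose first that $\Phi\in\T^0_k(\C)$ and $\Phi_{\C^m}=0$. On a small coordinate ball, choose models $f_0,\dots,f_{2d}$ of $g+\lambda_l\omega$ for distinct small $\lambda_l$, all in the same $\C^N$ with $N\ge\max\{m,k\}$. Let $c_l$ be the Lagrange coefficients, so that $P(1)=\sum c_lP(\lambda_l)$ for all polynomials $P$ of degree at most $2d$. On this ball, $\varphi^\Phi=\sum c_lf_l^*\Phi_{\C^N}$.

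Apply Lemma~\ref{lem:constant} to $\Phi_{\C^N}$. By Lemma~\ref{lem:gauss}, the product $Z_l\cdot Z_l$ depends only on $g$, and hence not on $l$. By invariant theory, $Q$ is a polynomial in the real and imaginary parts of the hermitian products of $a$ and $b$. So at a point $x$, the element $Q(A_l,B_l)$ is obtained by evaluating this polynomial on the tensor $g_x+\lambda_l\omega_x$. As a polynomial in $\lambda_l$ it has degree at most $2d$.

Its value at $1$ is the pullback of $Q$ under a complex linear isometric embedding $T_xM\to\C^N$. This pullback is zero, because $\Phi_{\C^m}=0$. Therefore $\sum c_l\widehat\Omega(Z_l,A_l,B_l)=0$, and $\varphi^\Phi=0$ by Lemma~\ref{lem:substitution}. Treating each homogeneous component separately, we see that $\Phi_{\C^m}=0$ implies $\varphi^\Phi=0$ for all $\Phi\in\T^0(\C)$.

Now suppose that $\Phi_{\C^m}\ne0$, and let $\Phi^{(k)}$ be the lowest homogeneous component that is nonzero on $\C^m$. The lower components contribute nothing to $\varphi^\Phi$, and the higher ones contribute to $\Fil_{k+1}$. By (V3), with $f_l$ and $c_l$ as above,
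$$
\sigma_x^k(\varphi^\Phi)=\sum_l c_l\,(d_xf_l)^*\Phi^{(k)}_{\C^N}.
$$
The linear maps $d_xf_l$ are models for the constant structures $g_x+\lambda_l\omega_x$ on $T_xM$. For $\lambda=1$, an isomorphism with $\C^m$ is a model. By Proposition~\ref{prop:extension}, the sum equals $\Phi^{(k)}_{\C^m}\neq0$. Thus $\varphi^\Phi\ne0$.
\end{proofof}

\begin{proofof}{Corollary~\ref{cor:spaceforms}}
The holomorphic isometries of a complex space form of complex dimension $m$ act transitively, with stabilizer $\U(m)$. Taking the symbol at one point embeds the invariant valuations in $\Fil_k$, modulo those in $\Fil_{k+1}$, into $\Val_k(\C^m)^{\U(m)}$. So the invariant smooth valuations form a space of dimension at most $\dim\Val(\C^m)^{\U(m)}$.

The valuations $\varphi^\Phi$ with $\Phi\in\T^0(\C)$ are invariant by (N1). By Theorem~\ref{thm:almost}, they form a space of exactly this dimension. Hence $\mu=\varphi^\Phi$ for some $\Phi$, and the assertion is (N1).
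\end{proofof}

\begin{remark}
For $\F=\Hq$, Theorem~\ref{thm:natural} maps the algebra $\T^0(\Hq)$, whose Poincar\'e series was computed in \cite{Ber}, into the valuations on any hyperk\"ahler manifold. We do not determine the kernel of this map. Nor do we claim a hyperk\"ahler version of Theorem~\ref{thm:kaehler}: hyperk\"ahler submanifolds are totally geodesic, so Lemma~\ref{lem:tangent} has no analogue there.
\end{remark}

\end{document}
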